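# Functional equations of D-finite functions come from algebraic groups and Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every algebraic change of variable $\varphi$ of infinite order, we determine all solutions $f$ of linear differential equations over $\mathbb C(x)$ such that $f,\ f\circ\varphi,\ f\circ\varphi\circ\varphi,\dots$ are algebraically dependent. Transcendental examples exist only when $\varphi$ comes from an affine correspondence on a one-dimensional algebraic group, or from a Hecke correspondence on a Shimura curve. In each case we list them. No assumption is made on the order, the singularities or the Galois group of the equation. We also prove a Lindemann–Weierstrass theorem on algebraic independence for arbitrary $E$-functions.

## 1. Introduction

A function is *D-finite* if it satisfies a nonzero linear differential equation over $\mathbb C(x)$. Given an algebraic function $\varphi$, which D-finite functions satisfy a nontrivial polynomial equation
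$$P\big(x,\ f(x),\ f(\varphi(x)),\ \dots,\ f(\varphi^{\circ n}(x))\big)=0\ ?$$
The classical examples are the exponential, the logarithm, the multiplication of elliptic integrals, and Landen's transformation $\mathrm K\big(\tfrac{2\sqrt x}{1+x}\big)=(1+x)\mathrm K(x)$, which underlies Gauss's arithmetic–geometric mean. We show that all examples are of these kinds.

### 1.1. Previous results

- Di Vizio, Hardouin and Wibmer [DHW] studied the question by difference Galois theory. For $\varphi=x+1$ and $\varphi=qx$ they settled the equations $y'=b$ and $y'=ay$, and partly $y'=ay+b$. For almost simple Galois groups they proved independence under a non-integrability hypothesis, which they verified for Airy's equation.
- Schäfke and Singer [SS], extending work of Ramis, Bézivin and Gramain, settled the case where $P$ is *linear* and $\varphi$ is $x+1$, $qx$ or $x^\ell$.
- The theorems of [ADH] and [ADHW] start from a *linear difference* equation, for the same three operators. They do not apply to nonlinear $P$.
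- For algebraic $\varphi$, Margulis's commensurator criterion [Ma] applies when the correspondence is étale [MoS], or when the equation uniformizes a Fuchsian lattice [CFN]. Further examples of symmetries of infinite order appear in [B+] and [AM].

To my knowledge, the general question was open even for $\varphi=x+1$.

### 1.2. The main theorem

Let $\Omega$ be the algebraic closure of $\mathbb C(x)$. Let $\mathcal U$ be its universal Picard–Vessiot extension: it has constants $\mathbb C$ and is generated by the solutions of all linear differential equations over $\Omega$. A *substitution* is a $\mathbb C$-automorphism $\sigma$ of $\mathcal U$ that preserves $\Omega$ and obeys the chain rule $(\sigma f)'=\sigma(x)'\,\sigma(f')$. One thinks of $\sigma f$ as $f\circ\varphi$, where $\varphi=\sigma(x)$.

By uniqueness of Picard–Vessiot extensions, every $\mathbb C$-automorphism of $\Omega$ extends to a substitution. For the same reason, this setting covers every differential field with constants $\mathbb C$ on which $f\mapsto f\circ\varphi$ is defined: its D-finite elements embed in $\mathcal U$ compatibly with a substitution. Examples are Laurent series, and meromorphic functions on a $\varphi$-stable domain.

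Call $f$ *$\sigma$-algebraic* if $f,\sigma f,\sigma^2f,\dots$ are algebraically dependent over $\mathbb C(x)$, or equivalently generate a field of finite transcendence degree. These elements form a relatively algebraically closed subfield of $\mathcal U$.

If $\sigma^n x=x$ for some $n\ge1$, every element is $\sigma$-algebraic. **From now on $\sigma$ has infinite order**, meaning that $\sigma^nx\ne x$ for all $n\geq1$. Equivalently, no iterate of $\sigma$ fixes a nonconstant element of $\Omega$.

We define five *special* types of substitution, each with a curve $Y$ and a field $\mathcal E_\sigma$. The first four are the *group types*. In the table, $c$ ranges over $\mathbb C$, $\zeta$ is the Weierstrass zeta function, and $\vartheta$ is the Weierstrass sigma function.

| Type | Condition | $Y$ | Generators of $\mathcal E_\sigma$ over $\Omega$ |
|---|---|---|---|
| S | $\sigma z=z+1$ for some $z\in\Omega$ | $\mathbb G_a$ | $e^{R(z)}$ for $R\in\mathbb C[z]$ |
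| Q | $\sigma u=qu$ for some $u\in\Omega\setminus\mathbb C$, $q\in\mathbb C$ | $\mathbb G_m$ | $\log u$, $u^c$; if $q\in\overline{\mathbb Q}$, also $\exp(cu^r)$ for $r\in\mathbb Q$ |
| M | $(\sigma u)^b=u^a$ for some $u\in\Omega\setminus\mathbb C$ and integers $a\neq\pm b$ | $\mathbb G_m$ | $\log u$, $u^c$ |
| E | $\sigma z=\lambda z+\mu$, where $u=(\wp(z),\wp'(z))$ is a nonconstant $\Omega$-point of an elliptic curve $E/\mathbb C$ | $E$ | $z$, $\zeta(z)$, $e^{cz}$, $\vartheta(z+c)/\vartheta(z)$ |

In types Q and M we put $z=\log u$.

**Type H.** Let $B$ be a quaternion algebra over a totally real field of degree $d$, split at exactly one real place. The real points of its norm-one group are $\mathbf B=\mathrm{SL}_2(\mathbb R)\times \mathrm{SU}(2)^{d-1}$. Let $\Gamma\subset \mathbf B$ be a torsion-free arithmetic subgroup, and put $Y=\Gamma\backslash\mathbb H$.

We say that $\sigma$ has type H if, for some such $\Gamma$, there is a nonconstant point $y\in Y(\Omega)$ such that $(y,\sigma y)$ lies on a Hecke correspondence $\{(\Gamma\tau,\Gamma g\tau)\}$. Here $g\in\mathrm{PSL}_2(\mathbb R)$ commensurates $\Gamma$.

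The $d$ factors of $\mathbf B$ give regular singular connections $V_1,\dots,V_d$ of rank two on $Y$. Their monodromy representations are the $\operatorname{Aut}(\mathbb C)$-conjugates of that of $V_1$, and only that of $V_1$ is unbounded. We let $\mathcal E_\sigma$ be the Picard–Vessiot extension of $\Omega$ for $\bigoplus y^*V_i$. Its group is $\mathrm{SL}_2(\mathbb C)^d$, in which $\Gamma$ is Zariski dense. For modular curves, $\mathcal E_\sigma$ is generated by complete elliptic integrals.

**Theorem A.** *Let $\sigma$ be a substitution of infinite order and let $f\in\mathcal U$ be D-finite.*

1. *If $\sigma$ has type S, Q, M, E or H, then $f$ is $\sigma$-algebraic if and only if $f$ is algebraic over $\mathcal E_\sigma$.*
2. *Otherwise, $f$ is $\sigma$-algebraic if and only if $f$ is an algebraic function.*

Substitutions that move the constants, such as the shift of a parameter, are not treated here.

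### 1.3. Consequences

**Corollary B.** *Let $f\in\mathbb C((x))$ be D-finite and transcendental. For every integer $\ell\ge2$, the series $f(x^{\ell^n})$, $n\geq 0$, are algebraically independent over $\mathbb C(x)$. So are the $f(q^nx)$ for every transcendental $q$. The same holds for the $f(x+n)$ if instead $f\in\mathbb C((1/x))$.*

**Corollary C.** *Let $\sigma(x)$ be a rational function of degree at least $2$ that is not conjugate to a power map, a $\pm$Chebyshev polynomial or a Lattès map. Then no transcendental D-finite function is $\sigma$-algebraic.*

The next corollary removes, over $\mathbb C(x)$, the non-integrability hypothesis from the main criterion of [DHW].

**Corollary D.** *Let $L/\Omega$ be a Picard–Vessiot extension with almost simple group. Then the fields $L,\sigma L,\sigma^2L,\dots$ are algebraically independent over $\Omega$, unless $\sigma$ has type H and $L$ is algebraic over $\mathcal E_\sigma$.*

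For $E$-functions, a separate argument treats several dilations at once and gives an arithmetic statement. Siegel proved such a statement for the Bessel function $J_0$, and there are many extensions to hypergeometric functions. For general $E$-functions, the best result I know is Delaygue's theorem [De], which gives *linear* independence.

**Theorem E.** *Let $f$ be an $E$-function that does not lie in $\mathbb C[x^{\pm1},e^{\beta x}:\beta\in\mathbb C]$. There is a finite set $S_f$ with the following property. If $\alpha_1,\dots,\alpha_n\in\overline{\mathbb Q}\setminus S_f$ and no $\alpha_i/\alpha_j$ with $i\neq j$ is a root of unity, then $f(\alpha_1),\dots,f(\alpha_n)$ are algebraically independent.*

### 1.4. Method

The main difficulty in Theorem A is that the correspondence may be ramified and the monodromy need not be discrete. So no Fuchsian group is available at the start. In §5 we construct one, using harmonic measures at all places of the field of definition of the monodromy at once. The continuity argument there is modelled on Margulis's proof of superrigidity. Harmonic measures of this kind were used for complex projective structures by Deroin and Dujardin [DD]. Lemma 3.1 uses an idea of Hrushovski and Itai [HI].

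Standard differential Galois theory is taken from [PS].

## 2. Invariant extensions

A *PV extension* means a finitely generated Picard–Vessiot extension of $\Omega$ inside $\mathcal U$. Its Galois group is connected. Write $L^a$ for the relative algebraic closure of $L$ in $\mathcal U$, and call $L$ *invariant* if $\sigma(L^a)=L^a$. Every element of an invariant extension is $\sigma$-algebraic.

**Lemma 2.1.** *Every $\sigma$-algebraic D-finite function $f$ lies in an invariant PV extension.*

*Proof.* Let $L_0$ be the PV extension generated by the $\operatorname{Gal}(\mathcal U/\Omega)$-conjugates of $f$. Since $\sigma$ normalizes this group, $\sigma^mL_0$ is the PV extension generated by the conjugates of $\sigma^mf$.

For some $m\geq1$, the element $\sigma^mf$ is algebraic over $L=L_0\cdot\sigma L_0\cdots\sigma^{m-1}L_0$. Then so are its conjugates and their derivatives. Hence $\sigma L\subset L^a$, and comparing transcendence degrees gives $\sigma(L^a)=L^a$. ∎

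A *curve field* is a subfield $K\subset\Omega$ that is the function field of a complex curve. Let $X_K$ be its smooth projective model. The inclusion and $\sigma$ define two maps
$$p_0,\ p_1:\ X_{K\cdot\sigma K}\longrightarrow X_K .$$

Let $L$ be invariant, with group $G$ and Lie algebra $\mathfrak g$. Then $\mathfrak g$ consists of the $\Omega$-derivations of $L^a$ that commute with $d/dx$. Hence $\sigma$ acts on $\mathfrak g$ by conjugation.

Let $K$ be a curve field such that $\operatorname{Gal}(\mathcal U/K)$ stabilizes $L$. Every large enough $K$ has this property. The action of $\operatorname{Gal}(\mathcal U/K)$ on $\mathfrak g$ defines a meromorphic connection $M$ on $X_K$, the *adjoint connection*. Its Galois group over $\Omega$ is $\operatorname{Ad}G$.

For $\gamma\in\operatorname{Gal}(\mathcal U/K\cdot\sigma K)$, the actions of $\gamma$ and $\sigma^{-1}\gamma\sigma$ on $\mathfrak g$ are conjugate by the action of $\sigma$. This gives an isomorphism
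$$p_0^*M\cong p_1^*M \tag{1}$$
that respects Lie brackets. The same holds for the quotient of $\mathfrak g$ by any ideal stable under $\sigma$ and $\operatorname{Gal}(\mathcal U/K)$.

## 3. Primitives and exponentials

Put $\Omega^1=\Omega\,dx$. An *eigenform* is a nonzero $\omega\in\Omega^1$ with $\sigma\omega=\lambda\omega$ for some $\lambda\in\mathbb C$. A vector is *$\sigma$-finite* if its orbit spans a finite-dimensional space. If an iterate of $\sigma$ has an eigenform, that form is $\sigma$-finite, so $\sigma$ also has an eigenform.

**Lemma 3.1.** *A substitution has an eigenform if and only if it has group type.*

*Proof.* In the group types, $dz$ is an eigenform.

Conversely, let $\sigma\omega=\lambda\omega$. By the theory of generalized Jacobians [Se, Ch. V], we can write $\omega=u^*\eta$, where $\eta$ is an invariant form on a connected commutative algebraic group $A$ and $u\in A(\Omega)$. Let $C\subset A$ be the closed curve with generic point $u$. We may assume that the differences of points of $C$ generate $A$. Passing to a quotient, we may also assume that $\eta$ vanishes on no subgroup of positive dimension.

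Suppose that $\dim A\ge2$. Then the stabilizer of $C$ is finite, and we divide by it. If $\widetilde C$ is the normalization, a sum map $\widetilde C^N\to A$ is dominant, so $\pi_1(\widetilde C)$ has finite-index image in $\pi_1(A)$. Replace $A$ by the corresponding isogenous cover, to which $C$ lifts birationally. Now $C$ has trivial stabilizer and $\pi_1(\widetilde C)\to\pi_1(A)$ is onto. Consequently, for every isogeny $p$ onto $A$, the preimage of any translate of $C$ is irreducible and has stabilizer $\ker p$.

In any dimension, let $D\subset A\times A$ be the closed curve with generic point $(u,\sigma u)$. Let $A'$ be the subgroup generated by differences of points of $D$. The invariant form $\lambda\,\mathrm{pr}_1^*\eta-\mathrm{pr}_2^*\eta$ vanishes on $D$, hence on $A'$. By the condition on $\eta$, both projections $A'\to A$ have finite kernel. They are therefore isogenies.

If $\dim A=1$, then $D$ is a coset of $A'$. This gives type S or Q when $A=\mathbb G_a$, and type E when $A$ is elliptic. When $A=\mathbb G_m$ it gives $(\sigma u)^b=cu^a$ with $a,b$ coprime. The case $a=b$ is type Q, and $a=-b$ contradicts infinite order. In the other cases, rescaling $u$ gives type M.

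If $\dim A\geq2$, translate $D$ into $A'$. Under each projection it is the full preimage of a translate of $C$. So the two projections have the same kernel, which must be trivial. Thus $A'$ is the graph of an automorphism, and $\sigma$ preserves the curve field $\mathbb C(u)$. An automorphism of infinite order of a curve has type S, Q or E. ∎

**Lemma 3.2.** *The space $\mathfrak F$ of $\sigma$-finite forms is*

- *$\mathbb C[z]\,dz$ in type S;*
- *$\bigoplus_{r\in\mathbb Q}\mathbb C u^r\,dz$ in type Q;*
- *$\mathbb C\,dz$ in types M and E;*
- *zero if $\sigma$ does not have group type.*

*Proof.* The last case is Lemma 3.1. In the group types, $h\,dz$ is $\sigma$-finite exactly when $h$ is.

Let $V\subset\Omega$ be a finite-dimensional $\sigma$-stable space containing a nonconstant function. It generates a $\sigma$-stable curve field, and the poles of its elements form a finite nonempty invariant set. So the curve is $\mathbb P^1$. Moreover, either $\sigma z_1=z_1+1$ and $V\subset\mathbb C[z_1]$, or $\sigma u_1=q_1u_1$ and $V\subset\mathbb C[u_1^{\pm1}]$.

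In type S, take $V$ containing $z$ and $h$. Since $\sigma$ is not diagonalizable on $V$, the first case holds, and $z-z_1$ is constant. In type Q, take $V$ containing $u$ and $h$. Then the second case holds, and $u$ is a monomial in $u_1$. This proves the first two assertions.

In particular, in types S and Q every eigenform is exact, or else has eigenvalue $1$ and a pole. The form $dz$ of types M and E has neither property. So in these two types every $\sigma$-finite function is constant. ∎

For $R=\mathbb Q$ or $\mathbb C$, let $H^1(R)$ be the direct limit of $H^1(X,R)$ over all Zariski open subsets $X$ of the curves $X_K$. Then $H^1(\mathbb C)=\Omega^1/d\Omega$. Hodge theory gives a $\sigma$-equivariant decomposition
$$H^1(\mathbb C)=\{\text{logarithmic forms}\}\oplus\overline{\{\text{holomorphic forms}\}} .$$
By Lemma 3.2,
$$\text{the $\sigma$-finite part of }H^1(R)\text{ is }H^1(Y,R)\text{ in the group types, and }0\text{ otherwise.} \tag{2}$$

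**Proposition 3.3.** *Suppose that $dw\in\Omega^1$ or $dw/w\in\Omega^1$, and that $w$ is $\sigma$-algebraic. Then $w$ is algebraic over $\mathcal E_\sigma$ if $\sigma$ has group type, and $w\in\Omega$ otherwise. Conversely, in the group types all elements of $\mathcal E_\sigma$ are $\sigma$-algebraic.*

*Proof.* By Ostrowski's theorem, a primitive $w$ is $\sigma$-algebraic exactly when the class of $dw$ is $\sigma$-finite. So (2) settles primitives in both directions.

Now let $\omega=dw/w\in\Omega^1$. By Kolchin's theorem, $P(\sigma)\omega=dh/h$ for some nonzero $P\in\mathbb Z[T]$ and some $h\in\Omega^\times$.

There is a unique form $\omega^\sharp$ with no residues and real periods such that $\omega-\omega^\sharp$ is logarithmic. The map $\omega\mapsto\omega^\sharp$ is additive and commutes with pull-back. Hence $P(\sigma)\omega^\sharp=0$, and $\omega^\sharp\in\mathfrak F$. There are three cases.

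- In type S, $\omega^\sharp=dR(z)$ for a polynomial $R$.
- In type Q, $\omega^\sharp=d\sum_{r\neq0} c_ru^r$. Write $\sigma(u^r)=q_ru^r$. If $c_r\neq0$, then $P(q_r)=0$, so $q$ is algebraic.
- In all other cases, $\omega^\sharp=0$.

After dividing $w$ by $\exp\int\omega^\sharp$, we may therefore assume that $\omega$ is logarithmic.

The class of $\omega$ in $H^1(\mathbb Q)\otimes_{\mathbb Q}(\mathbb C/2\pi i\mathbb Q)$ is killed by $P(\sigma)$. By (2), it is zero or comes from a character of $\pi_1(Y)$. Every such character is the monodromy of a function $w_0$ of the form $u^c$ or $e^{cz}\vartheta(z+c')/\vartheta(z)$; in the second case this follows from Legendre's relation. Take $w_0=1$ if the class is zero. Then $d\log(w/w_0)$ is logarithmic with periods in $2\pi i\mathbb Q$, so $w/w_0\in\Omega$.

For the converse, let $P\in\mathbb Z[T]$ be a nonzero polynomial annihilating $\sigma$ on $H^1(Y,\mathbb Q)$. Then $P(\sigma)\,d\log w_0$ is logarithmic with periods in $2\pi i\mathbb Q$, so $w_0$ is $\sigma$-algebraic. For $e^{R(z)}$, use $P=(T-1)^{\deg R+1}$. For $\exp(cu^r)$, use the minimal polynomial of $q_r$. ∎

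## 4. The group types

The first two lemmas of this section hold in all five special types. Write $Y=\Gamma\backslash\mathbb D$. Here $\mathbb D=\mathbb H$ in type H. In the group types, $\mathbb D=\mathbb C$ with coordinate $z$, and $\Gamma$ is a group of translations.

The maps $p_0,p_1$ for $K=\mathbb C(Y)$ restrict to finite étale maps $Z\to Y$ from a single curve $Z$. (For type E, see the proof of Lemma 3.1.) Let $\Phi\subset\Omega$ be the union of the function fields of the finite étale covers of $Y$. Then $\sigma\Phi=\Phi$, and $Y$ may be replaced by any such cover.

Identify the universal cover of $Z$ with $\mathbb D$ so that $p_0$ lifts to the identity. Then $p_1$ lifts to some $g\in\operatorname{Aut}\mathbb D$.

We will use the following fact several times: *a non-solvable subgroup of $\mathrm{PSL}_2(\mathbb R)$ is discrete or dense.* Indeed, it normalizes the Lie algebra of its closure, and proper nonzero subalgebras have solvable normalizers.

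**Lemma 4.1.** *In type H, the group $\langle\Gamma,g\rangle$ is dense in $\mathrm{PSL}_2(\mathbb R)$. In every special type, a finite set $S\subset Y$ with $p_0^{-1}S=p_1^{-1}S$ is empty.*

*Proof.* If $\Gamma$ had finite index in $\langle\Gamma,g\rangle$, some nonconstant rational function on $Y$ would be $g$-invariant, hence fixed by $\sigma$. So the index is infinite. In type H the group is therefore not discrete, and so it is dense.

The preimage $\widetilde S\subset\mathbb D$ is a discrete set invariant under $\langle\Gamma,g\rangle$. In type H it must be empty.

In the group types, write $g(z)=\lambda z+\mu$ and suppose that $S\ne\emptyset$. The translations preserving $\widetilde S$ form a group $T$ containing $\Gamma$ with finite index, and $\lambda T=T$. So $\lambda$ is a root of unity. (If $\Gamma=0$, we are in type S and $\lambda=1$.) Then $\Gamma$ has finite index in $\langle\Gamma,g\rangle$, a contradiction. ∎

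By a *singular point* of a connection we mean a point where it has no basis of meromorphic solutions.

**Lemma 4.2.** *Let $\sigma$ be special and let $L$ be invariant. The compositum $L'$ of the $\operatorname{Gal}(\mathcal U/\Phi)$-conjugates of $L$ is an invariant PV extension. After replacing $Y$ by a finite étale cover, $L'$ is stable under $\operatorname{Gal}(\mathcal U/\mathbb C(Y))$, and its adjoint connection has no singular point on $Y$.*

*Proof.* Choose a finite Galois extension $K/\mathbb C(Y)$ such that $\operatorname{Gal}(\mathcal U/K)$ stabilizes $L$. Then $L$ has finitely many conjugates, and $L'$ is stable under $\operatorname{Gal}(\mathcal U/K\cap\Phi)$. It is invariant because $\sigma$ normalizes $\operatorname{Gal}(\mathcal U/\Phi)$.

Replace $\mathbb C(Y)$ by $K\cap\Phi$. Since $p_0$ and $p_1$ are étale, (1) shows that Lemma 4.1 applies to the set of singular points on $Y$. ∎

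**Proposition 4.3.** *If $\sigma$ has group type, every invariant extension $L$ has commutative Galois group $G$.*

*Proof.* Enlarge $L$ as in Lemma 4.2. We first show that the adjoint connection $M$ has commutative Galois group.

- If $Y=E$, then $M$ has no singular point and $\pi_1(Y)$ is commutative.
- If $Y=\mathbb G_m$, the exponential parts of $M$ at $0$ and $\infty$ form a finite subset of $\bigoplus_{r\ne0}\mathbb Cu^r$. By (1), this set is $\sigma$-stable. In type M, $\sigma$ multiplies exponents by $a/b\neq\pm1$. In type Q, it multiplies $u^r$ by $q_r$, which is not a root of unity. So only $0$ has a finite orbit. Thus $M$ is regular singular, with cyclic monodromy.
- If $Y=\mathbb G_a$, then (1) says that $M$ is part of a consistent differential and difference system for the shift. By [SS, Theorem 2], such a system is equivalent over $\mathbb C(z)$ to one with constant coefficients.

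Hence $\operatorname{Ad}G$ is commutative. So $G$ is the product of a torus and a unipotent group $U$ of nilpotency class at most two.

Suppose that $U$ is not commutative. Then $\dim U/[U,U]\ge2$, and the corresponding subfield of $L$ is generated by $\sigma$-algebraic primitives. By (2), we have $Y=E$, this subfield is $\Omega(z,\zeta(z))$, and $U$ is the Heisenberg group of dimension three. Writing down a unipotent $3\times3$ fundamental matrix, we find $w\in L$ with
$$dw=\zeta(z)\,dz+\eta,\qquad \eta\in\Omega^1 .$$
Let $X\to E$ be a finite map from a compact curve on which $\eta$ is defined. The residues of $\zeta(z)dz$ on $X$ do not depend on the branch, and their sum is $\deg(X/E)$. The residues of $\eta$ sum to zero. So $w$ has a logarithmic term at some point.

Call a place of $\Omega$ *bad* if $L$ has no differential $\Omega$-embedding into the field of Puiseux series at that place. We have just found a bad place. Badness depends only on $L^a$, so it is preserved by $\sigma$. It is also preserved by $\operatorname{Gal}(\Omega/\mathbb C(E))$. The bad places therefore lie over a finite nonempty set $S\subset E$ with $p_0^{-1}S=p_1^{-1}S$. This contradicts Lemma 4.1. ∎

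A PV extension with commutative group is generated by primitives and by exponentials of primitives. So Lemma 2.1 and Propositions 3.3 and 4.3 prove Theorem A in the group types.

## 5. Rigidity of monodromy under correspondences

The maps in the following theorem may be ramified, and the representation is arbitrary apart from Zariski density.

**Theorem 5.1.** *Let $p_0,p_1:Z\to X$ be finite morphisms of smooth connected complex algebraic curves. Suppose that no nonconstant rational function $h$ on $X$ satisfies $hp_0=hp_1$. Let $G=\prod G_j$ be a nonempty product of adjoint simple groups, and let $\rho=(\rho_j):\pi_1(X)\to G(\mathbb C)$ be a homomorphism. Suppose that each $\rho_j$ has Zariski-dense image, and that $p_0^*\rho$ and $p_1^*\rho$ are conjugate in $G(\mathbb C)$.*

*Then there are an arithmetic lattice $\Delta\subset\mathrm{PSL}_2(\mathbb R)$, a surjection $\pi_1(X)\to\Delta$, and an equivariant holomorphic map $\widetilde X\to\mathbb H$ inducing a nonconstant morphism $y:X\to\Delta\backslash\mathbb H$, such that:*

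1. *$(yp_0,yp_1)$ maps $Z$ into a Hecke correspondence;*
2. *each $G_j$ is $\mathrm{PGL}_2$, and $\rho_j$ is the map $\pi_1(X)\to\Delta\subset\mathrm{PGL}_2(\mathbb C)$, up to conjugation and an automorphism of $\mathbb C$.*

We need three tools. A linear map over a local field is *proximal* if it has a single eigenvalue of maximal modulus, counted with multiplicity. A representation is *strongly irreducible* if it preserves no finite union of proper nonzero subspaces.

**Lemma 5.2.** *Let $X$ be a smooth complex algebraic curve and let $W$ be a vector space over a local field. Let $\rho:\pi_1(X)\to\mathrm{GL}(W)$ be strongly irreducible, with a proximal element in its image. There is a unique family $(\nu_x)_{x\in\widetilde X}$ of probability measures on $\mathbb P(W)$ such that*

- *$\nu_{\gamma x}=\rho(\gamma)\nu_x$ for all $\gamma\in\pi_1(X)$;*
- *$x\mapsto\int h\,d\nu_x$ is harmonic for every continuous real function $h$.*

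*No $\nu_x$ gives positive mass to a proper projective subspace.*

*Proof.* Brownian motion on $X$ is recurrent. Fix $x_0\in\widetilde X$. The Lyons–Sullivan discretization [LS, BL] gives a probability measure $\mu$ of full support on $\pi_1(X)$ with the following property. Restriction to the orbit of $x_0$ is an isometric isomorphism from the bounded harmonic functions on $\widetilde X$ onto the bounded $\mu$-harmonic functions on $\pi_1(X)$. This isomorphism fixes the constants, so it and its inverse preserve positivity.

Apply it to the functions $\gamma\mapsto\int h\,d(\rho(\gamma)\nu_{x_0})$. We see that $(\nu_x)\mapsto\nu_{x_0}$ is a bijection from families as in the statement onto $\mu$-stationary probability measures on $\mathbb P(W)$.

By the theorem of Furstenberg and Guivarc'h–Raugi, which needs no moment hypothesis, there is exactly one stationary measure, and it gives no mass to proper subspaces [BQ, Ch. 4]. Finally, $x_0$ was arbitrary. ∎

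The next construction is classical; compare [Ro].

**Lemma 5.3.** *Let $\mathcal F\supsetneq\mathbb C$ be a field of meromorphic functions on a connected Riemann surface $R$. Let $\Sigma$ be the set of valuation rings of $\mathcal F$ induced by points of $R$. Then $\Sigma$ is a Riemann surface, the map $R\to\Sigma$ is holomorphic and onto, and the functions in $\mathcal F$ descend to $\Sigma$. Pulling $\mathcal F$ back by a holomorphic surjection $R'\to R$ does not change $\Sigma$.*

*Proof.* For $a\in R$, choose $t\in\mathcal F$ of least positive order $e$ at $a$. All orders at $a$ are multiples of $e$, so every element of $\mathcal F$ is a Laurent series in $t$. The series converges, since $t$ is the $e$-th power of a local coordinate.

Hence two points near $a$ induce the same valuation ring exactly when $t$ takes the same value at them. We use $t$ as a chart. If $b$ induces the same ring as $a$, the expansions in $t$ at $a$ and $b$ agree, so the charts agree. Transition maps are holomorphic. Distinct points of $\Sigma$ are separated by the values of some element of $\mathcal F$, so $\Sigma$ is Hausdorff. The last assertion is clear from the construction. ∎

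**Picard's theorem.** *Let $\Lambda$ be a Fuchsian group and $X$ an algebraic curve. Let $\widetilde X\to\mathbb H$ be a nonconstant holomorphic map, equivariant for a homomorphism $\pi_1(X)\to\Lambda$. Then $\Lambda$ is a lattice and $X\to\Lambda\backslash\mathbb H$ is algebraic.*

This is a standard form of the big Picard theorem: the map extends over each puncture of $X$, with value a point or a cusp of $\Lambda\backslash\mathbb H$.

### Proof of Theorem 5.1

Choose lifts $\tilde p_i:\widetilde Z\to\widetilde X$. They are surjective, by path lifting for finite maps. By hypothesis, there is $a\in G(\mathbb C)$ with
$$\rho(p_{1*}\gamma)=a\,\rho(p_{0*}\gamma)\,a^{-1}\qquad(\gamma\in\pi_1(Z)).$$
Regard $G$ as split over $\mathbb Q$. Choose a finitely generated field $k\subset\mathbb C$ such that $G(k)$ contains $a$ and the image of $\rho$. Put $t_j=\operatorname{tr}\operatorname{Ad}\rho_j$.

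**Step 1: places.** An *unbounded place* is a pair $v=(j,\iota)$, where $\iota$ embeds $k$ in a field $F$ equal to $\mathbb C$ or to a finite extension of some $\mathbb Q_p$, and $\iota\rho_j$ has unbounded image.

An element of $k$ that is not an algebraic integer has modulus greater than $1$ under some $p$-adic embedding (compare [Ti, §4]). Also, $k\cap\overline{\mathbb Q}$ is a number field. If some $j$ had no unbounded place, the values of $t_j$ would be integers of this number field with bounded conjugates. They would be finite in number, contrary to Zariski density. So every $j$ has an unbounded place.

Fix an unbounded place $v$. The adjoint representation is absolutely irreducible, so $\iota t_j$ is unbounded, by Burnside's theorem. Thus some $\operatorname{Ad}\iota\rho_j(\gamma)$ has an eigenvalue of modulus greater than $1$. If exactly $r$ of its eigenvalues have maximal modulus, it is proximal on $\bigwedge^r\operatorname{Lie}G_j$. It is then proximal on a nontrivial irreducible summand $W_v$.

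The map $G_j\to\mathrm{PGL}(W_v)$ is a closed embedding. Every Zariski-dense subgroup of $G_j$ acts strongly irreducibly on $W_v$. So Lemma 5.2 gives a family $\nu^v$ on $\widetilde X$. The image of $\pi_1(Z)$ has finite index in $\pi_1(X)$, so the uniqueness in Lemma 5.2 also applies on $Z$. It yields
$$\nu^v_{\tilde p_1(\xi)}=a\,\nu^v_{\tilde p_0(\xi)}\qquad(\xi\in\widetilde Z). \tag{3}$$
If $\gamma$ is proximal on $W_v$, then $\nu^v_{\gamma^nx}$ tends to the Dirac mass at the attracting line of $\gamma$. In particular, $\nu^v$ is not constant.

**Step 2: a Riemann surface on which the correspondence is an automorphism.** Consider all holomorphic functions on $\widetilde X$ whose real part has the form $x\mapsto\int h\,d\nu^v_x$, for some $v$ and $h$. Let $\mathcal F$ be the field they generate, and let $\pi:\widetilde X\to\Sigma$ be given by Lemma 5.3.

Each $\nu^v$ descends to a continuous family on $\Sigma$. The surface $\Sigma$ carries a nonconstant bounded harmonic function, so it is hyperbolic. The group $\pi_1(X)$ preserves $\mathcal F$ and so acts on $\Sigma$. Let $\Delta\subset\operatorname{Aut}\Sigma$ be its image.

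By (3), $\tilde p_0^*\mathcal F=\tilde p_1^*\mathcal F$. Hence there is $g\in\operatorname{Aut}\Sigma$ with
$$\pi\tilde p_1=g\,\pi\tilde p_0 . \tag{4}$$
It follows that $g\,(p_{0*}\gamma)\,g^{-1}=p_{1*}\gamma$ on $\Sigma$. So $g$ commensurates $\Delta$.

Let $\Lambda\subset\operatorname{Aut}\Sigma\times G(k)$ be generated by $(g,a)$ and the pairs $(\gamma,\rho(\gamma))$. Every $(\lambda,b)\in\Lambda$ satisfies $\nu^v_{\lambda s}=b\,\nu^v_s$ for all $s\in\Sigma$ and all $v$.

**Step 3: continuity.** *If $(\lambda_n,b_n)\in\Lambda$ and $\lambda_n\to1$, then $b_n\to1$ in $G_j(F)$ at every unbounded place.*

We have $b_n\nu^v_s\to\nu^v_s$ for every $s$. Suppose that $(b_n)$ is unbounded in $\mathrm{PGL}(W_v)$. After rescaling, a subsequence tends to a nonzero singular matrix. Since $\nu^v_s$ gives no mass to the kernel of this matrix, the limit of $b_n\nu^v_s$ is supported on its image. This contradicts Lemma 5.2.

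So $(b_n)$ is bounded. Any limit point $b$ fixes all the $\nu^v_s$, and hence all their limits. In particular, $b$ fixes the $\pi_1(X)$-orbit of an attracting line pointwise. The Zariski closure of this orbit is irreducible, so it lies in one eigenspace of $b$. The orbit spans $W_v$, so $b=1$. This proves the claim.

Applied to constant sequences, the claim shows that $\Lambda\to\operatorname{Aut}\Sigma$ is injective. We now regard $\Lambda=\langle\Delta,g\rangle$ as a subgroup of $\operatorname{Aut}\Sigma$, and $\rho$ as a homomorphism on $\Lambda$. By Zariski density, $\Delta$ is not solvable.

**Step 4: $\Lambda$ is dense in $\mathrm{PSL}_2(\mathbb R)$.** Suppose that $\Lambda$ is discrete. Its lifts to the universal cover of $\Sigma$ form a Fuchsian group. By Picard's theorem, $X\to\Lambda\backslash\Sigma$ is a nonconstant morphism of algebraic curves. By (4), its composites with $p_0$ and $p_1$ agree, contrary to the hypothesis.

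So $\operatorname{Aut}\Sigma$ is neither discrete nor solvable. The only hyperbolic surfaces with non-discrete automorphism group are the disc, the punctured disc and the annuli, and the last two have solvable groups. Hence $\Sigma=\mathbb H$, and $\Lambda$ is dense in $\mathrm{PSL}_2(\mathbb R)$.

**Step 5: $\Delta$ is arithmetic.** Let $(j,\iota)$ be an unbounded place. By Step 3, $\iota\rho_j$ extends to a continuous homomorphism $\mathrm{PSL}_2(\mathbb R)\to G_j(F)$ with Zariski-dense image. The source is connected, so $F=\mathbb C$.

The complex span of the image of $\mathfrak{sl}_2(\mathbb R)$ is a nonzero ideal of $\operatorname{Lie}G_j$. So $G_j=\mathrm{PGL}_2$, and $\iota\rho_j$ is conjugate to the inclusion of $\Lambda$. Since $\iota$ extends to an automorphism of $\mathbb C$, this proves assertion 2.

We have shown that no $p$-adic place is unbounded. So $t_1(\Delta)$ consists of integers of $k\cap\overline{\mathbb Q}$. For $\delta\in\Delta$, each conjugate of $t_1(\delta)$ either has modulus at most $3$, or equals $\operatorname{tr}\operatorname{Ad}\delta$. The second case occurs for at least one fixed embedding. Therefore $\operatorname{tr}\operatorname{Ad}$ takes only finitely many values on each bounded subset of $\Delta$.

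Thus $\Delta$ is not dense, and so it is discrete. By Picard's theorem, $\Delta$ is a lattice and $y:X\to\Delta\backslash\mathbb H$ is algebraic. Its commensurator contains the dense group $\Lambda$, so $\Delta$ is arithmetic by Margulis's criterion [Ma, Ch. IX]. Assertion 1 is (4). ∎

## 6. End of the proof of Theorem A

In type H, the element $g$ comes from $B^\times$, and so lifts to some $\tilde g\in\mathbf B$. Conjugation by $\tilde g$ identifies $p_0^*V_i$ with $p_1^*V_i$ on a finite cover of $Z$. So $\mathcal E_\sigma$ is invariant, and its elements are $\sigma$-algebraic. By Proposition 4.3, type H excludes the group types.

We may therefore assume that $\sigma$ has no eigenform. Let $L\ne\Omega$ be invariant. We shall show that $\sigma$ has type H and that $L\subset\mathcal E_\sigma$.

By Proposition 3.3, the group $G$ of $L$ has no nontrivial commutative quotient. Hence $\mathfrak g$ is perfect and the radical $N$ of $G$ is unipotent. Put $\mathfrak n=\operatorname{Lie}N$, and write $\mathfrak s=\mathfrak g/\mathfrak n=\bigoplus\mathfrak s_j$ as a nonempty sum of simple ideals.

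Choose $n\geq1$ such that $\sigma^n$ acts on $\mathfrak s$ by an inner automorphism. Choose $K$ so large that $\operatorname{Gal}(\mathcal U/K)$ also acts on $\mathfrak s$ by inner automorphisms. Let $M_j$ be the connection on $X_K$ given by $\mathfrak s_j$. It remains irreducible on every finite cover. In §6.1 and §6.2, the maps $p_0,p_1$ are those of $\sigma^n$.

### 6.1. The $M_j$ are regular singular

We use the following theorem of Sabbah and T. Mochizuki ([Sa]; [MoT, Chs. 13 and 16]).

*An irreducible meromorphic connection on a compact Riemann surface has a wild harmonic metric adapted to its Deligne–Malgrange filtration, unique up to a constant factor. Such metrics pull back to such metrics. The characteristic polynomial of the associated Higgs field has meromorphic coefficients. Near a pole, the eigenvalues of the Higgs field are, modulo logarithmic forms, a fixed nonzero multiple of the differentials of the exponential parts.*

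Suppose that $M_j$ is irregular. Then its Higgs field is not nilpotent. So some coefficient $\kappa$ of the characteristic polynomial is a nonzero meromorphic $m$-differential, with $m\geq1$.

By (1) and uniqueness, $p_0^*\kappa=p_1^*\kappa$. An $m$-th root of $\kappa$ in $\Omega^1$ is then an eigenform of $\sigma^n$. This is a contradiction.

### 6.2. The semisimple quotient

By Schlesinger's theorem, the monodromy of $M_j$ is Zariski dense in the adjoint group $G_j$ of $\mathfrak s_j$. By Selberg's lemma, we may enlarge $K$ so that the monodromy group of $\bigoplus M_j$ is torsion-free.

Let $X$ be $X_K$ minus the points with nontrivial local monodromy. These local monodromies have infinite order, so (1) gives $p_0^{-1}X=p_1^{-1}X$. The two pull-backs of the monodromy are conjugate in $\prod G_j$, because $\sigma^n$ acts by an inner automorphism.

Theorem 5.1 now applies. Choose a torsion-free subgroup $\Gamma$ of finite index in $\Delta$ that lifts to the norm-one group of a quaternion algebra, and lift $y$ to an $\Omega$-point of $\Gamma\backslash\mathbb H$. We find that $\sigma^n$ has type H. By the Riemann–Hilbert correspondence, each $M_j$ is isomorphic over $\Omega$ to some $\operatorname{ad}V_i$.

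In fact we may take $n=1$. Since $\sigma$ permutes the $\mathfrak s_j$, it carries $M_1$ to some $M_j$ over $\Omega$. Conjugating the monodromy by an automorphism of $\mathbb C$, we see that $\sigma$ carries $\operatorname{ad}V_1$ to some $\operatorname{ad}V_i$. Only $V_1$ has unbounded monodromy, so $i=1$. Conjugating back, $\sigma$ preserves the isomorphism class of every $M_j$. So it preserves every $\mathfrak s_j\cong\mathfrak{sl}_2$, on which all automorphisms are inner.

Thus $\sigma$ has type H, and the fixed field $L^N$ is algebraic over $\mathcal E_\sigma$. The group of $\mathcal E_\sigma$ is simply connected, so $L^N\subset\mathcal E_\sigma$.

### 6.3. The unipotent radical is trivial

The field $L\mathcal E_\sigma$ is a solvable extension of $\mathcal E_\sigma$, and so are its conjugates over $\Phi$. We may therefore enlarge $L$ as in Lemma 4.2 and still have $L^N\subset\mathcal E_\sigma$.

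Suppose that $\mathfrak n\ne0$, and consider
$$\mathfrak h=\mathfrak g/[\mathfrak n,\mathfrak n]=W\rtimes\mathfrak s,\qquad W\ne0 .$$
Since $\mathfrak g$ is perfect, $W^{\mathfrak s}=0$. So the group of inner automorphisms of $\mathfrak h$ has the form $W\rtimes H$, with $H$ semisimple.

The connection attached to $\mathfrak h$ has no singular point on $Y=\Gamma\backslash\mathbb H$. It is regular at the cusps, because its composition factors over $\Omega$ occur in tensor products of the $V_i$. After shrinking $\Gamma$, its monodromy is therefore a homomorphism with Zariski-dense image
$$\rho:\Gamma\to W\rtimes H,\qquad \rho(\gamma)=(c(\gamma),r(\gamma)).$$
Here $r:\mathbf B\to H$ is an algebraic homomorphism and $c$ is a cocycle. By density, the class $[c]\in H^1(\Gamma,W)$ is nonzero.

Write $W=\bigoplus_m\operatorname{Sym}^m(\mathbb C^2)\otimes U_m$, where the $U_m$ are representations of $\mathrm{SU}(2)^{d-1}$. Note that $d=1$ if $Y$ has cusps. By the Eichler–Shimura isomorphism ([Sh, Ch. 8], [BN]), every class in $H^1(\Gamma,W)$ has a unique representative of the form
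$$\alpha=\sum_m\Big((\tau e_1+e_2)^m\otimes f_m(\tau)\,d\tau+(\bar\tau e_1+e_2)^m\otimes\overline{h_m(\tau)}\,d\bar\tau\Big).$$
Here $f_m$ is a vector-valued modular form and $h_m$ is a vector-valued cusp form, both of weight $m+2$. The same holds for subgroups of finite index.

Let $\alpha\neq0$ represent $[c]$. The group $\mathbf B$ acts on $W$-valued forms by $\alpha|\beta=r(\beta)^{-1}\beta^*\alpha$, and $\Gamma$ fixes $\alpha$.

By (1), there is $a\in\operatorname{Aut}\mathfrak h$ such that $\rho(\tilde g\gamma\tilde g^{-1})=a\rho(\gamma)a^{-1}$ for all $\gamma$ in a subgroup $\Gamma_1$ of finite index. By the conjugacy of Levi subalgebras, $a=wa_0$, where $w\in W$ and $a_0\mathfrak s=\mathfrak s$.

Comparing linear parts, $b=r(\tilde g)^{-1}a_0|_W$ commutes with $r(\Gamma_1)$, and hence with $r(\mathbf B)$. Comparing cocycles, $\alpha|\tilde g$ and $b\alpha$ represent the same class in $H^1(\Gamma_1,W)$. By uniqueness,
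$$\alpha|\tilde g=b\,\alpha .$$
So the finite-dimensional space $\operatorname{End}_{\mathbf B}(W)\,\alpha$ is stable under the closure $J$ of $\langle\Gamma,\tilde g\rangle$ in $\mathbf B$.

By Lemma 4.1 and the compactness of $\mathrm{SU}(2)$, the group $J$ maps onto $\mathrm{PSL}_2(\mathbb R)$. Its Lie algebra is normalized by the Zariski-dense group $\Gamma$, so it is an ideal. Hence $J\supset\mathrm{SL}_2(\mathbb R)$.

The kernel of the action of $J$ on $\operatorname{End}_{\mathbf B}(W)\,\alpha$ is normal and contains $\Gamma$. So it contains $[\mathrm{SL}_2(\mathbb R),\Gamma]=\mathrm{SL}_2(\mathbb R)$. Thus $f_m$ and $h_m$ are modular of positive weight for all of $\mathrm{SL}_2(\mathbb R)$, and so they vanish. This contradicts $\alpha\ne0$. Therefore $N=1$ and $L\subset\mathcal E_\sigma$.

### 6.4. Conclusion

With Lemma 2.1, this proves Theorem A, except that the pair $(\Gamma,y)$ was produced by the proof. Suppose that a pair $(\Gamma,y)$ is given in advance. Applying the above to $L\mathcal E_\sigma$ gives a second pair, whose field $\mathcal E_\sigma'$ contains $L\mathcal E_\sigma$.

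Then $\operatorname{ad}V_1$ is isomorphic over $\Omega$ to some $\operatorname{ad}V_i'$. The two families $\{\operatorname{ad}V_i\}$ and $\{\operatorname{ad}V'_i\}$ are full sets of $\operatorname{Aut}(\mathbb C)$-conjugates, so they coincide over $\Omega$. Hence $\mathcal E_\sigma'$, and with it $L$, is algebraic over $\mathcal E_\sigma$. ∎

## 7. Proofs of the corollaries

**Corollary B.** Suppose that $f$ is $\sigma$-algebraic. In the first two cases, Theorem A shows that $f$ is algebraic over $\Omega(\log x,x^{c_1},\dots,x^{c_m})$, where $1,c_1,\dots,c_m$ are linearly independent over $\mathbb Q$. In the third case, $f$ is algebraic over $\Omega(e^{R_1},\dots,e^{R_m})$, where the polynomials $R_i$ are linearly independent over $\mathbb Q$ modulo constants.

By the Kolchin–Ostrowski theorem, these generators are algebraically independent over the field of Puiseux series containing $f$. So $f\in\Omega$, a contradiction. ∎

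**Corollary C.** Let $\varphi=\sigma(x)$ be rational of degree at least $2$, and suppose that $\sigma$ is special. Then $\sigma$ maps $\Phi(x)$ into itself, and hence onto itself by comparing degrees over $\Phi$.

Choose $Y$ so that the minimal polynomial of $x$ over $\Phi$ is defined over $\mathbb C(Y)$. Lemma 4.1 applies to the branch locus of $\mathbb C(Y)(x)$ over $Y$, so this locus is empty and $x\in\Phi$. Thus $x$ is a rational function on $Y$, and $x\circ g=\varphi\circ x$ on $\mathbb D$.

Let $\Gamma_x\supset\Gamma$ be the discrete group of automorphisms of $\mathbb D$ that fix $x$. Then $g\Gamma_xg^{-1}\subset\Gamma_x$. In type H, equality holds by comparing covolumes. So $\langle\Gamma,g\rangle$ normalizes a lattice, contrary to Lemma 4.1. Type S is impossible by comparing degrees.

In the remaining types, $g$ descends to the quotient of $\mathbb C$ by the translations in $\Gamma_x$. So $\varphi$ is a finite quotient of an affine map of a cylinder or a torus. Such a map is conjugate to a power map, a $\pm$Chebyshev polynomial or a Lattès map [Mi]. For all other $\varphi$, part 2 of Theorem A applies. ∎

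**Corollary D.** By the Goursat–Ribet lemma, a subalgebra of a product of simple Lie algebras that maps onto every pair of factors is the whole product. So if the fields are dependent, then $(\sigma^iL)^a=(\sigma^jL)^a$ for some $i<j$.

All elements of $L$ are then $\sigma$-algebraic. By Theorem A, $\sigma$ is special and $L$ is algebraic over $\mathcal E_\sigma$. The group of $L$ is not commutative, so the type is H. ∎

## 8. Proof of Theorem E

Let $\mathcal L$ be the minimal operator of $f$, let $V$ be its solution space, and let $G_f$ be its Galois group over $\mathbb C(x)$. By André's theorem [An], the solutions continue holomorphically along every path in $\mathbb C^\times$, the point $0$ is regular singular, and the exponential parts at $\infty$ have the form $\beta x$.

We label the characters of the exponential torus $T_f\subset G_f$ by the corresponding numbers $\beta$. Let $\mathcal W\subset\mathbb C^\times$ be the finite set of nonzero weights of $T_f$ on $\operatorname{Lie}G_f$.

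**The set $\mathcal W$ is not empty.** The logarithms of the Stokes matrices lie in the sum of the nonzero weight spaces of $\operatorname{Lie}G_f$ [PS, Ch. 8]. If $\mathcal W$ were empty, the Stokes matrices would be trivial, and the monodromy would commute with $T_f$. Each weight component $f_\beta$ of $f$ would then be single-valued, and $e^{-\beta x}f_\beta$ would have moderate growth at $0$ and $\infty$. So $e^{-\beta x}f_\beta$ would be a Laurent polynomial, contrary to the hypothesis on $f$.

**The set $S_f$.** For $\omega\in\mathcal W$, let $V_\omega\neq0$ be the $G_f$-submodule of $V$ generated by $(\operatorname{Lie}G_f)_\omega V$. It is the solution space of a right factor of $\mathcal L$, so its elements have finitely many common zeros. Let $S_f$ consist of these zeros for all $\omega$, the poles of the coefficients of the monic operator $\mathcal L$, and $0$.

**Reduction to the Galois group.** Put $f_i(x)=f(\alpha_ix)$. Let $V^{(i)}$ be the space of solution germs at $x=1$ of its minimal operator. Let $G\subset\prod\mathrm{GL}(V^{(i)})$ be the joint Galois group, and let $G_i\cong G_f$ be its projections. Define regular functions on $G^0$ by
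$$F_i(\gamma)=(\gamma f_i)(1).$$

Suppose that $P(f(\alpha_1),\dots,f(\alpha_n))=0$, where $P$ has algebraic coefficients. The $f_i$, their derivatives and the constant $1$ satisfy a differential system that is regular at $x=1$. By Beukers's lifting theorem [Be], $P$ is the specialization at $x=1$ of a polynomial relation over $\overline{\mathbb Q}[x]$ among these functions.

Apply $\gamma\in G^0$ to this relation and set $x=1$. This gives $P(F_1,\dots,F_n)=0$. So it suffices to show that the $F_i$ are algebraically independent. By induction, it suffices to find one $F_i$ that is transcendental over the others.

**Finding $F_i$.** The abelian group $\mathbb C^\times/\text{torsion}$ is torsion-free, so it has a translation-invariant total order. Choose $i$ with $\alpha_i$ maximal, and choose $\omega\in\mathcal W$ maximal. The classes of the $\alpha_j$ are distinct, so $\alpha_i\omega\notin\alpha_j\mathcal W$ for $j\neq i$.

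The exponential torus of $G$ has nonzero weights $\alpha_j\mathcal W$ on $\operatorname{Lie}G_j$. Therefore $(\operatorname{Lie}G)_{\alpha_i\omega}$ maps to zero in $\operatorname{Lie}G_j$ for $j\ne i$, and maps onto $(\operatorname{Lie}G_i)_{\alpha_i\omega}$.

Let $N$ be the identity component of the kernel of $G\to\prod_{j\ne i}G_j$. The span of the vectors $\nu v-v$, for $\nu\in N$ and $v\in V^{(i)}$, is $G$-stable. By the previous paragraph it contains the rescaled copy of $V_\omega$. Since $\alpha_i\notin S_f$, some vector in this span does not vanish at $1$.

The group $G/G^0$ corresponds to a cover of $\mathbb P^1$ branched only over $0$ and $\infty$. It is therefore generated by the monodromy at $0$, which fixes $f_i$. So $G^0f_i$ spans $V^{(i)}$. It follows that $F_i(\nu\gamma)\ne F_i(\gamma)$ for some $\nu\in N$ and $\gamma\in G^0$.

The other $F_j$ are $N$-invariant. Since $N$ is connected, the $N$-invariant functions form a relatively algebraically closed subfield of $\mathbb C(G^0)$. Hence $F_i$ is transcendental over the other $F_j$. ∎
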